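\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\newcommand{\Sp}{\mathbf S^2}
\newcommand{\PP}{\mathbb P}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title{Stability of iterated function systems on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite Iterated Function System of real-analytic area-preserving diffeomorphisms of the sphere which contains an irrational rotation has the area as its only stationary measure, unless it preserves a finite union of parallels. When the stationary measure is unique, the system is either conjugate to a system of rotations or expanding on average. Asymptotic stability, the e--property and the Strong Law of Large Numbers follow. On an arbitrary closed oriented surface we classify the stationary measures of systems whose group contains a twist and does not preserve its invariant circles as a foliation. In particular, for the random composition of any two different standard maps, every ergodic stationary measure is the Lebesgue measure or is finitely supported.
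\end{abstract}

\maketitle

\section{Introduction}

Random compositions of circle homeomorphisms are by now well understood, see \cite{Ant, DKN, Mal}. Szarek and Zdunik \cite{SZ} obtained uniqueness of the stationary measure, the e--property and the Strong Law of Large Numbers from one assumption: some generator is conjugate to an irrational rotation. The remaining generators and the probabilities are arbitrary, and no absolutely continuous noise is present. The Central Limit Theorem was added in \cite{SZ2}.

In this paper we prove theorems of the same kind in dimension two, for real-analytic maps which preserve area. Here there is no order and no synchronization. For linear maps of the torus the stationary measures were classified in \cite{BFLM, BQ}. For nonlinear maps the basic result is due to Brown and Rodriguez Hertz \cite{BRH}: a hyperbolic ergodic stationary measure is finitely supported or absolutely continuous, unless its stable direction does not depend on the future. The last case cannot occur in a system which is expanding on average, and such systems equidistribute and mix exponentially fast \cite{BZ, Chung, DD}.

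The difficulty is to check this hypothesis for given maps. It is known near algebraic examples, notably for perturbations of rotations of the sphere \cite{DK}, and for suitably chosen systems with many generators \cite{Pot}. It is known for large groups of automorphisms of projective surfaces, where algebraic geometry is available \cite{CD1, CD2, CD3}. For the standard map, Blumenthal, Xue and Young \cite{BXY} treated a large parameter with absolutely continuous noise, and Chung \cite{Chung} a large parameter with sufficiently many random phases.

Our results need no assumption of smallness, largeness or genericity, and the probabilities are arbitrary. Suppose that the group generated by a system on the sphere contains one irrational rotation. We show that \emph{the area is the only stationary measure if and only if no finite union of parallels is invariant} (Theorem \ref{sphere}). In that case \emph{the system is analytically conjugate to a system of rotations or is expanding on average} (Theorem \ref{dichotomy}). This is a global counterpart of the local theorem of Dolgopyat and Krikorian \cite{DK}. On a general surface the rotation is replaced by a twist (Theorem \ref{twist}). As an application, \emph{for any two different standard maps every ergodic stationary measure is the Lebesgue measure or is finitely supported} (Theorem \ref{standard}). The pair is expanding on average whenever the difference of the parameters is not an integer multiple of $\pi$ (Theorem \ref{twistexp}).

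\

The paper is divided as follows. Section 2 contains the notation and the results that we quote. In Section 3 we recall stable manifolds and prove a lemma on entropy.

The main step is made in Section 4. We show there that a stationary measure which is not invariant produces either a finite invariant family of analytic curves, or a curve whose images under the whole group never cross. The argument starts from \cite{BRH} and uses an idea of Cantat and Dujardin \cite{CD1}.

In Sections 5 and 6 we confront this alternative with a rotation and with a twist, and obtain the classification of stationary measures.

Expansion on average is proved in Section 7. Asymptotic stability, the e--property and the Strong Law of Large Numbers are deduced in Section 8.

\section{Notation}

Let $S$ be a closed connected real-analytic surface with an analytic area form $m$ of total mass one. The corresponding measure is also denoted by $m$. We fix an analytic Riemannian metric with area form $m$ and write $d$ for the distance. The bundle of tangent lines is denoted by $PTS$.

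Let $\Gamma=\{g_1,\dots,g_k\}$ be a family of analytic diffeomorphisms preserving the form $m$, and let $p=(p_1,\dots,p_k)$ be a probability vector with positive entries. The pair $(\Gamma,p)$ is an \emph{Iterated Function System}. By $G$ we denote the \emph{group} generated by $\Gamma$. We do not assume that $\Gamma$ contains the inverses of its elements. The Markov operator and its dual are
$$
P\nu=\sum_{i}p_i\,\nu\circ g_i^{-1},\qquad P^*\varphi=\sum_i p_i\,\varphi\circ g_i .
$$
A Borel probability measure $\nu$ is \emph{stationary} if $P\nu=\nu$. We reserve the word \emph{invariant} for measures and sets preserved by every element of $G$. The system is \emph{asymptotically stable} if $P^n\nu$ converges weakly to the same limit for every probability measure $\nu$. It has the \emph{e--property} if the sequence $(P^{*n}\varphi)$ is equicontinuous for every $\varphi\in C(S)$.

Let $\Omega$ be the space of sequences $\omega=(\omega_0,\omega_1,\dots)$ with entries in $\{1,\dots,k\}$, with the shift $\sigma$ and the product measure $\PP$ given by $p$. Put $g^n_\omega=g_{\omega_{n-1}}\circ\dots\circ g_{\omega_0}$. If $\nu$ is an ergodic stationary measure, then $\PP\times\nu$ is ergodic for the skew product $(\omega,x)\mapsto(\sigma\omega,g_{\omega_0}x)$. Its Lyapunov exponents are $\pm\lambda$, where $\lambda=\lambda(\nu)\ge0$. When $\lambda>0$, the vectors $v\in T_xS$ with $\|Dg^n_\omega v\|\to0$ form, almost surely, a line $E^s(\omega,x)$. The system is \emph{expanding on average} if there are $n\ge1$ and $c>0$ such that
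$$
\int\log\|Dg^n_\omega v\|\,d\PP(\omega)\ge c\qquad\text{for all unit vectors } v\in TS .
$$

We shall need maximal analytic continuations of arcs. Consider the set of all germs of nonsingular analytic curves in $S$. Topologize it by declaring that the germs along any embedded open analytic arc form an open set. By the identity theorem this is a Hausdorff one-dimensional manifold, immersed in $S$. Its connected components will be called \emph{curves}. A curve carries an arclength, so it is a line or a circle. We use the same letter for a curve and for its image in $S$. The group $G$ permutes the curves, and two different curves have at most countably many common points. Two curves, possibly equal, \emph{cross} if they contain germs at the same point with different tangent lines. Recall that the zero set of a nonzero analytic function on $S$ is covered by countably many points and curves.

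We use the following known results. The first one is the invariance principle.

\begin{thm}[\cite{Cr}, \cite{AV}]\label{IP}
Consider finitely many $C^1$ diffeomorphisms of a closed manifold, chosen independently with positive probabilities. An ergodic stationary measure with no negative Lyapunov exponent is invariant.
\end{thm}

\begin{thm}[{\cite[Theorem 3.4]{BRH}}]\label{BR}
Let $\nu$ be an ergodic stationary measure of $(\Gamma,p)$ with $\lambda(\nu)>0$. Then $\nu$ is finitely supported, or $\nu$ is absolutely continuous and invariant, or there is a measurable line field $E$ with $E^s(\omega,x)=E(x)$ for $\PP\times\nu$-almost every $(\omega,x)$.
\end{thm}

The third result describes what expansion on average gives. It is used only in Section 8.

\begin{thm}\label{known}
Suppose that a finite system of $C^2$ area-preserving diffeomorphisms of $S$ is expanding on average.
\begin{enumerate}
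\item Every ergodic stationary measure is finitely supported or equal to $m$. If $x$ has an infinite orbit, then $\frac1n\sum_{j<n}P^j\delta_x\to m$ weakly \cite[Theorems C and D]{Chung}.
\item For such $x$ we also have $P^n\delta_x\to m$ weakly \cite{BZ}.
\item Let the probabilities be equal and let $0<\beta<1$. There is $\gamma>0$ such that for almost every $\omega$, some $C_\omega<\infty$, all $n$ and all $\varphi,\psi\in C^\beta(S)$,
$$
\Big|\int\varphi\cdot\psi\circ g^n_\omega\,dm-\int\varphi\,dm\int\psi\,dm\Big|\le C_\omega e^{-\gamma n}\|\varphi\|_{C^\beta}\|\psi\|_{C^\beta}
$$
\cite[Theorem 1.1]{DD}. Since maps may be repeated, this covers all rational probabilities.
\end{enumerate}
\end{thm}

\section{Auxiliary results}

The first lemma is the usual maximum principle.

\begin{lem}\label{max}
Let $\nu$ be an ergodic stationary measure. If $\nu$ has an atom, it is the uniform measure on a finite $G$-orbit. If $\nu$ has no atoms and gives positive mass to a curve, it is carried by a finite invariant family of curves.
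\end{lem}

\begin{proof}
In the second case different curves meet in null sets. So the numbers $\nu(L)$ have sum at most one, and their maximum is attained on a finite family of curves. Since $\nu(L)=\sum_ip_i\nu(g_i^{-1}L)$, each $g_i^{-1}$ maps this family into itself, and hence onto itself. By ergodicity its union has full measure. The proof for atoms is the same.
\end{proof}

In the rest of this section $\nu$ is an ergodic stationary measure with $\lambda>0$. Let $(X,\mu,F)$ be the natural extension of the skew product. A point $z\in X$ determines $\omega=\omega(z)\in\Omega$ and the points $x_n=x_n(z)=g^n_\omega(x_0)$ of $S$.

We recall Lyapunov charts, see \cite{LQ, BRH}. The maps $g_i$ and the exponential map extend holomorphically to a complex neighbourhood of $S$. The construction of the charts uses only a bound on second derivatives, so it is valid in this neighbourhood, as in \cite{CD1}. Fix a sufficiently small $\varepsilon>0$ and use the maximum norm on $\mathbb R^2$ and $\mathbb C^2$. After removing an $F$-invariant null set from $X$, we have a measurable function $r$ with small positive values and a measurable family of linear isomorphisms $C_z:\mathbb R^2\to T_{x_0}S$ such that
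$$
e^{-\varepsilon}\le r(Fz)/r(z)\le e^{\varepsilon},\qquad \|C_z\|\le1,\qquad\|C_z^{-1}\|\le1/r(z).
$$
Moreover, with $\Phi_z=\exp_{x_0}\circ\, C_z$, the map $\Phi_{Fz}^{-1}\circ g_{\omega_0}\circ\Phi_z$ is holomorphic on the bidisc $\{|s|,|u|<r(z)\}$ and has the form $(s,u)\mapsto(as,bu)+h(s,u)$, where
$$
|a|\le e^{-\lambda+\varepsilon},\quad |b|\ge e^{\lambda-\varepsilon},\quad h(0)=0,\quad Dh(0)=0,\quad \|Dh\|\le\varepsilon .
$$
Note that the chart at $z$ covers the ball of radius $r(z)^2$ about $x_0$ in $S$. The graph transform gives the following standard facts.

\begin{itemize}
\item[(W1)] The points of the bidisc whose forward orbits stay in the successive bidiscs form the graph of a holomorphic function $u=\varphi_z(s)$, $|s|<r(z)$. It is real for real $s$, and $\varphi_z(0)=\varphi_z'(0)=0$, $|\varphi'_z|\le1/10$. In the charts these graphs are contracted by the factor $e^{-3\lambda/4}$ at each step. We denote the image of the graph under $\Phi_z$ by $W^{\mathbb C}_\loc(z)$ and its real part by $W_\loc(z)$.

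\item[(W2)] The set
$$
W(z)=W(\omega,x_0)=\Big\{y\in S:\limsup_{n\to\infty}\tfrac1n\log d(g^n_\omega y,x_n)\le-\lambda/2\Big\}
$$
is the increasing union of the arcs $(g^n_\omega)^{-1}W_\loc(F^nz)$. It is an injectively immersed analytic line, hence an open interval in a curve. The norm of $Dg^n_\omega$ on its tangent lines tends to zero, uniformly on compact subintervals.

\item[(W3)] For each $n$, the image under $g_\omega^n$ of the real segment $\Phi_z(\{0\}\times(-r(z),r(z)))$ contains an arc $V_n(z)$ through $x_n$ which, in the chart at $F^nz$, is the graph of a $\frac1{10}$-Lipschitz function $s=\psi(u)$, $|u|<r(F^nz)$. The preimage $(g^n_\omega)^{-1}V_n(z)$ lies within distance $e^{-\lambda n/2}$ of $x_0$.
\end{itemize}
We also need the following consequence of (W1).
\begin{itemize}
\item[(W4)] If $\omega(z)=\omega(z')$ and the discs $W^{\mathbb C}_\loc(z)$, $W^{\mathbb C}_\loc(z')$ have a common point, then they coincide near it.
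\end{itemize}
Indeed, the $n$-th images of both discs lie within distance $O(e^{-3\lambda n/4})$ of $x_n$, while the charts shrink at most like $e^{-2\varepsilon n}$. So for large $n$ both images are contained in $W^{\mathbb C}_\loc(F^nz)$.

The next lemma says that $\nu$ behaves like an invariant measure on sets saturated by stable manifolds. The partition in the proof is that of Ma\~n\'e \cite{Mane}.

\begin{lem}\label{entropy}
Let $A\subset X$ have positive measure, let $\delta>0$ and let $B\subset S$ be a Borel set. Suppose that $1_B(x_0(z))=1_B(x_0(z'))$ for all $z,z'$ in a set of full measure which satisfy $\omega(z)=\omega(z')$ and, for some $n\ge0$,
\begin{equation}\label{rel}
F^nz,\ F^nz'\in A,\qquad x_n(z')\in W_\loc(F^nz),\qquad d(x_n(z),x_n(z'))<\delta .
\end{equation}
Then $\nu(g_i^{-1}B)=\nu(B)$ for every $i$.
\end{lem}

\begin{proof}
Making $A$ and $\delta$ smaller, we may assume that $r\ge r_0>0$ on $A$ and $\delta\le r_0^2$. Let $\Lambda\ge e^{2\varepsilon}$ be a Lipschitz constant for all $g_i$. The return time $\tau$ to $A$ is integrable over $A$ by Kac's lemma. For each $t\ge1$ divide $S$ into $O(\Lambda^{4t})$ Borel sets $Q$ of diameter less than $\delta\Lambda^{-2t}$. Take the partition of $X$ formed by $X\setminus A$ and the sets $\{z\in A:\tau(z)=t,\ x_0(z)\in Q\}$, and refine it according to the value of $\omega_0$. Since $\tau$ is integrable, the resulting partition has finite entropy. Let $\xi_n(z)$ be the atom containing $F^nz$.

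Suppose that $\xi_n(z)=\xi_n(z')$ for all $n\ge N$ and that $z$ visits $A$ infinitely often. From time $N$ on, the two points use the same maps and visit $A$ together. If $n\ge N$ and $n+t$ are consecutive visits, then for $0\le j<t$
$$
d(x_{n+j}(z),x_{n+j}(z'))<\delta\Lambda^{j-2t}\le r_0^2e^{-2\varepsilon j}\le r(F^{n+j}z)^2 .
$$
By (W1), condition \eqref{rel} holds at these visits. It follows that, for every $N$, the variable $1_B(x_0)$ is almost surely a measurable function of $\omega$ and $\xi_N,\xi_{N+1},\dots$. Consequently $1_B(x_1)$ is measurable, modulo null sets, with respect to each of the $\sigma$-algebras
$$
\mathcal G_N=\sigma(\omega_1,\omega_2,\dots;\ \xi_N,\xi_{N+1},\dots),\qquad N\ge1 .
$$

Write $\mathrm H$ for entropy and $\mathrm I$ for mutual information. The sequence $c_N=\mathrm I(\omega_0;\mathcal G_N)$ is nonincreasing. The variables $\omega_j$ are independent and $\xi_j$ determines $\omega_j$. So the chain rule and stationarity give
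$$
\begin{aligned}
c_1+\dots+c_n&=\mathrm I(\omega_0,\dots,\omega_{n-1};\ \xi_n,\xi_{n+1},\dots)\le \mathrm I(\xi_0,\dots,\xi_{n-1};\ \xi_n,\xi_{n+1},\dots)\\
&=\mathrm H(\xi_0,\dots,\xi_{n-1})-n\,\mathrm H(\xi_0\mid\xi_1,\xi_2,\dots)=o(n).
\end{aligned}
$$
Hence $c_N\to0$, and $1_B(x_1)$ is independent of $\omega_0$. The conditional probability that $x_1\in B$ given $\omega_0=i$ equals $\nu(g_i^{-1}B)$, and the lemma follows.
\end{proof}

\section{Stable curves}

The main result of this section holds for every system $(\Gamma,p)$.

\begin{thm}\label{curves}
Let $\nu$ be an ergodic stationary measure which is not invariant. Then one of the following holds.
\begin{itemize}
\item[(a)] The measure $\nu$ is carried by a finite invariant family of curves.
\item[(b)] All curves are $\nu$-null, and there is a curve $L$, whose closure in $S$ has positive $\nu$-measure, such that $gL$ and $g'L$ do not cross for any $g,g'\in G$.
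\end{itemize}
\end{thm}

Such a measure has no atoms by Lemma \ref{max}, and $\lambda>0$ by Theorem \ref{IP}. We need two lemmas. The first is a real-analytic version of an argument of Cantat and Dujardin \cite[Section 9]{CD1}, which goes back to a lemma of Bedford, Lyubich and Smillie \cite{BLS} on tangencies of holomorphic discs.

\begin{lem}\label{germ}
Let $\nu$ be as in Theorem \ref{curves}. For $\nu$-almost every $x$, the germ of $W(\omega,x)$ at $x$ is the same for $\PP$-almost all $\omega$.
\end{lem}

\begin{proof}
By Theorem \ref{BR} we have $E^s(\omega,x)=E(x)$ almost surely. Suppose that the lemma is false. By Fubini's theorem there are $\omega'\in\Omega$, $r_0>0$ and a Borel set $A\subset X$ of positive measure such that for every $z\in A$, with $x=x_0(z)$:
\begin{itemize}
\item there is a point $\zeta(x)\in X$ over $(\omega',x)$ with $r(\zeta(x))\ge r_0$;
\item $E^s(\omega(z),x)=E^s(\omega',x)$;
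\item the germs of $W(z)$ and $W(\omega',x)$ at $x$ are different.
\end{itemize}

We claim that there are $z,z_j\in A$ with $\omega(z_j)=\omega(z)$ such that the points $y_j=x_0(z_j)$ lie on $W_\loc(z)$, differ from $x=x_0(z)$ and converge to $x$. If not, there are $\delta>0$ and $A'\subset A$ of positive measure for which \eqref{rel}, with $A'$ in place of $A$ and $\omega(z)=\omega(z')$, forces $x_n(z)=x_n(z')$. It then forces $x_0(z)=x_0(z')$. So Lemma \ref{entropy} applies to every Borel set, and $\nu$ is invariant. This contradiction proves the claim.

Choose holomorphic coordinates $(s,u)$ centred at $x$ and real on $S$, in which $W^{\mathbb C}_\loc(\zeta(x))$ is the axis $u=0$. Near $x$ the arc $W_\loc(z)$ is the graph of an analytic function
$$
\psi(s)=cs^q+O(s^{q+1}),\qquad c\ne0,\quad q\ge2,
$$
and $y_j=(s_j,\psi(s_j))$ with $s_j\to0$, $s_j\ne0$. The tangent line of this graph at $y_j$ is contracted along $\omega(z)$, so it equals $E^s(\omega(z),y_j)=E^s(\omega',y_j)$. Thus the tangent lines at $y_j$ of the discs $W^{\mathbb C}_\loc(\zeta(y_j))$ converge to the $s$-axis.

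By (W1), these discs contain the images of $\{|t|<r_0\}$ under uniformly bounded holomorphic maps which send $0$ to $y_j$ with derivative of norm at least $r_0$. Hence, for large $j$, they contain the graphs of holomorphic functions $\chi_j$, defined on a fixed small disc about $s=0$, such that
$$
|\chi_j|<1,\qquad \chi_j(s_j)=\psi(s_j)\neq0,\qquad\chi_j'(s_j)=\psi'(s_j).
$$
If $\chi_j$ had a zero, it would vanish identically by (W4). Therefore $-\log|\chi_j|$ is a positive harmonic function. Harnack's gradient estimate at $s_j$ gives
$$
\left|\frac{\psi'(s_j)}{\psi(s_j)}\right|\le C\log\frac1{|\psi(s_j)|},
$$
with $C$ independent of $j$. The left side is asymptotic to $q/|s_j|$, and the right side is $O(\log(1/|s_j|))$. This is a contradiction.
\end{proof}

Equality of germs does not yet give equality of stable manifolds, since these could be different intervals of one curve. The second lemma excludes this. The two components into which $x_0$ divides the line $W(z)$ are called its \emph{branches}.

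\begin{lem}\label{branch}
Let $\nu$ be an ergodic stationary measure without atoms, with $\lambda>0$. For almost every $z$, the closure in $S$ of each branch of $W(z)$ has positive $\nu$-measure. In particular, if all curves are $\nu$-null, then $W(z)$ is almost surely a whole curve.
\end{lem}

\begin{proof}
Call a branch \emph{thin} if its closure is $\nu$-null. Let $\Sigma(\omega,x)$ be the union of the closures of the thin branches of $W(\omega,x)$. Since $\nu(g_i^{-1}B)\le\nu(B)/p_i$ for every Borel set $B$, the preimage under $g^n_\omega$ of a thin branch of $W(F^nz)$ is a thin branch of $W(z)$.

Suppose that thin branches occur with positive probability. Then there is a set $A$ of positive measure on which, say, the branch containing the part $s>0$ of $W_\loc(z)$ is thin. We may assume that on $A$ the function $r$ is bounded below and $(x_0,C_z)$ is as close as we wish to a fixed value. Then there is one square $[-\ell,\ell]^2$, in a fixed chart, with the following property. If $F^nz\in A$, then $W_\loc(F^nz)$ contains a graph $u=\varphi(s)$ and $V_n(z)$ contains a graph $s=\psi(u)$, both passing through $x_n$. Here $\varphi,\psi:[-\ell,\ell]\to[-\ell/2,\ell/2]$ are $\frac15$-Lipschitz, and the part of the first graph to the right of $x_n$ lies on a thin branch. We call these graphs horizontal and vertical.

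Let $z,z'$ be random points with law $\mu$ which have the same $\omega$ and are conditionally independent given $\omega$. Then $\omega$, $x=x_0(z)$ and $x'=x_0(z')$ are independent. By the Cauchy--Schwarz inequality, $F^nz$ and $F^nz'$ both lie in $A$ with probability at least $\mu(A)^2$. Since $\nu$ has no atoms, $d(x,x')>2e^{-\lambda n/2}$ with probability tending to one. When all this happens, the vertical graphs of $z$ and $z'$ are disjoint, because their preimages are disjoint by (W3). So one of them lies to the right of the other. By symmetry, for large $n$, the event that $F^nz,F^nz'\in A$ and the vertical graph of $z'$ lies on the right has probability at least $\mu(A)^2/3$.

On this event the horizontal graph of $z$ meets the vertical graph of $z'$ to the right of $x_n(z)$, that is, on a thin branch. Taking the preimage of the intersection point, we get
$$
d\big(x',\Sigma(\omega,x)\big)\le e^{-\lambda n/2}.
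$$
Letting $n\to\infty$, we find that $x'\in\Sigma(\omega,x)$ with probability at least $\mu(A)^2/3$. But $\Sigma(\omega,x)$ is $\nu$-null, while $x'$ has law $\nu$ and is independent of $(\omega,x)$. This contradiction proves the first statement.

If $W(z)$ is a proper subinterval of a curve, then one of its branches is relatively compact in that curve. The closure of this branch in $S$ lies on the curve. This gives the second statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
If some curve has positive mass, (a) holds by Lemma \ref{max}. Assume that all curves are null. By Lemmas \ref{germ} and \ref{branch}, for $\nu$-almost every $x$ there is a curve $L(x)$, whose closure has positive measure, such that
$$
W(\omega,x)=L(x)\qquad\text{for $\PP$-almost every }\omega .
$$
Since $g_{\omega_0}W(z)=W(Fz)$, we have $L(g_ix)=g_iL(x)$ for every $i$ and almost every $x$.

Call a curve \emph{contracted} if, for $\PP$-almost every $\omega$, the norm of $Dg^n_\omega$ on its tangent lines tends to zero uniformly on compact pieces. Two contracted curves cannot cross, since area-preserving maps cannot shrink two independent vectors to zero. For $g\in G$ put
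$$
B_g=\{x:\ gL(x)\text{ is contracted}\}.
$$
By (W2) these sets are measurable, and $\nu(B_{\mathrm{id}})=1$.

If $z,z'$ are typical points with the same $\omega$ which satisfy \eqref{rel}, then $W(z)=W(z')$, and so $L(x_0(z))=L(x_0(z'))$. Thus Lemma \ref{entropy} applies to $B_g$, with $A=X$. Also $g_i^{-1}B_g=B_{gg_i}$ modulo $\nu$. Therefore $\nu(B_{gg_i})=\nu(B_g)$ for all $g\in G$ and all $i$. It follows that $\nu(B_g)=1$ for every $g$ in the \emph{group} $G$. For a typical $x\in\bigcap_{g}B_g$ the curve $L=L(x)$ satisfies (b).
\end{proof}

\section{Uniqueness of a stationary measure}

In this section $S=\Sp$ is the round sphere, and we assume that $G$ contains a rotation $R$ of infinite order. Let $K$ be the circle group of rotations about its axis and let $Y$ be the vector field generating $K$. The orbits of $K$, including the two poles, are called \emph{parallels}. We say that the system is \emph{admissible} if no nonempty finite union of parallels is invariant. For instance, $\{R,g\}$ is admissible for every analytic diffeomorphism $g$ which preserves the form $m$ and preserves no such union.

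\begin{thm}\label{sphere}
Assume that $G$ contains a rotation of infinite order. The following conditions are equivalent:
\begin{enumerate}
\item the system is admissible;
\item $m$ is the only stationary measure;
\item every orbit of the semigroup generated by $\Gamma$ is dense.
\end{enumerate}
\end{thm}

Let $\hat G$ be the group generated by $G$ and $K$. Every element of $\hat G$ is a $C^1$ limit of elements of $G$. So closed invariant sets and invariant measures, on $\Sp$ or on $PT\Sp$, are preserved by $\hat G$.

\begin{lem}\label{trans}
Let the system be admissible. At every point, two of the vector fields $g_*Y$, $g\in G$, are linearly independent. The group $\hat G$ acts transitively on $PT\Sp$, and $m$ is the only invariant probability measure on $\Sp$.
\end{lem}

\begin{proof}
The set $Z$ of points where no two of the fields are independent is closed and invariant, so it is a union of parallels. If $Z=\Sp$, then every $g\in G$ maps parallels into parallels, and so does its inverse. Then the set of the two poles is invariant, which is excluded. Hence one of the analytic functions $m(g_*Y,g'_*Y)$ is not identically zero. It vanishes on $Z$, and it has finitely many zeros on some great circle through the poles. So $Z$ is a finite union of parallels, and $Z=\emptyset$.

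The flow of $g_*Y$ is $gKg^{-1}\subset\hat G$. Thus the orbits of $\hat G$ in $\Sp$ are open, and there is only one. The group $K$ is transitive on the lines at a pole, so $\hat G$ is transitive on $PT\Sp$. Finally, write an invariant measure as $\varphi\, m$, where $\varphi$ is a distribution. The fields $g_*Y$ are divergence free, so they annihilate $\varphi$. Hence $\varphi$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
A nonempty closed set mapped into itself by all $g_i$ carries a stationary measure. So (2) implies (3), and clearly (3) implies (1).

Assume (1), and suppose that $\nu\ne m$ is an ergodic stationary measure. By Lemma \ref{trans} it is not invariant. Theorem \ref{curves} gives a nonempty invariant family $\mathcal L$ of curves, which is finite in case (a) and has no crossings in case (b). The closure of the set of tangent lines of these curves is invariant. By Lemma \ref{trans},
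\begin{equation}\label{dense}
\text{the tangent lines of the curves of $\mathcal L$ are dense in }PT\Sp .
\end{equation}

In case (a), some power $R^N$, $N\ge1$, preserves each $L\in\mathcal L$ together with its orientation. It acts on $L$ as an isometry of the arclength. This isometry is not the identity, since $R^N$ fixes only the poles. So $L$ is a circle, or a complete line on which $R^N$ is a translation. In both cases $L$ is covered by the images of one compact piece under the powers of $R^N$. The tangent lines of $\mathcal L$ therefore lie in the $K$-orbit of finitely many compact smooth paths in $PT\Sp$. This is a compact set of zero volume in a three-dimensional manifold, contrary to \eqref{dense}.

In case (b), by \eqref{dense}, some $L\in\mathcal L$ contains a short open arc $\gamma$ transverse to the parallels. Its images under $K$ foliate an open band, and the arcs $R^n\gamma$ form a dense set of leaves. By \eqref{dense} again, some $L'\in\mathcal L$ contains an arc in the band which is transverse to this foliation. This arc meets an open set of leaves. So $L'$ crosses $R^nL$ for some $n$, a contradiction.
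\end{proof}

\begin{rem}
On the torus, even a generator with dense orbits does not force uniqueness, so the theorem of \cite{SZ} does not extend literally to all surfaces. Let $g_1$ be a hyperbolic element of $\mathrm{SL}(2,\mathbb Z)$. Let $g_2$ be a minimal translation by a vector from the stable line of $g_1$. Both maps preserve the stable line through $0$ and act on it by $t\mapsto\beta t$ and $t\mapsto t+t_0$, with $|\beta|<1$. This affine system has a stationary probability measure, whose image in the torus is singular. Thus case (a) of Theorem \ref{curves} does occur, even with a dense curve.
\end{rem}

\section{Twists and standard maps}

We return to a general surface $S$. Suppose that $f\in G$ preserves a nonconstant analytic function $H$. This function has finitely many critical values, and the complement of the critical levels is a finite union of annuli. Each of them has analytic action-angle coordinates $(\theta,I)$, with $\theta\in\mathbb R/\mathbb Z$, in which $H$ is a strictly monotone function of $I$. A suitable power of $f$ preserves every annulus and has there the form
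\begin{equation}\label{aa}
(\theta,I)\mapsto(\theta+\rho(I),I).
\end{equation}
We call $f$ a \emph{twist} if the analytic function $\rho$ is nonconstant on every annulus. We then replace $f$ by this power. Our hypothesis is the following.
\begin{itemize}
\item[(T)] The group $G$ contains a twist $f$ with first integral $H$, and $dH\wedge d(H\circ g)\not\equiv0$ for some $g\in G$.
\end{itemize}
A nonempty closed invariant set on which $H$ takes finitely many values will be called \emph{exceptional}. Finite orbits are exceptional.

\begin{thm}\label{twist}
Assume {\rm (T)}. Every ergodic stationary measure is carried by an exceptional set or is the normalized restriction of $m$ to an invariant open set.
\end{thm}

\begin{proof}
Let $\nu$ be an ergodic stationary measure. By Lemma \ref{max} we may assume that it has no atoms.

\emph{Suppose first that $\nu$ is carried by a finite invariant family $\mathcal L$ of curves.} It suffices to show that $H$ is constant on each of them, for then the closure of their union is exceptional. Passing to a power, we may assume that $f$ preserves each curve of $\mathcal L$ and its orientation.

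Let $H$ be nonconstant on $L\in\mathcal L$. Then the levels of $H$ in $L$ are discrete, and $L$ contains a graph $\theta=\varphi(I)$ over an interval $J$ in one of the annuli. Suppose that some $f^q$, $q\ge1$, has a fixed point in $L$. Then every orbit of $f^q$ in $L$ converges to a fixed point in one direction of time, while staying in one level of $H$. So $f^q$ is the identity on $L$. This gives $q\rho(I)\in\mathbb Z$ on $J$, which is impossible. Hence $f$ has no periodic points in $L$. In particular $L$ is not a circle, on which the levels would be finite. Thus $L$ is a line and $L=\bigcup_{n\in\mathbb Z}f^nL_0$ for a compact piece $L_0$.

Let $\mathcal T\subset PTS$ be the closure of the set of tangent lines of $\mathcal L$. It is invariant. Its projection to $S$ contains every circle with $I\in J$ and $\rho(I)$ irrational, so it contains an open band $U$. Call a value of $H$ \emph{special} if it is critical for $H$ or for the restriction of $H$ to a curve of $\mathcal L$, or if its level contains a circle with $\rho'=0$. There are countably many special values. So the special levels and the curves of $\mathcal L$ form a set $N$ of zero area.

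We claim that a line $\ell\in\mathcal T$ at a point $y\notin N$ equals $\ker dH$. Indeed, $\ell=\lim Df^{n_j}\ell_j$, where the $\ell_j$ are tangent lines of one of the pieces $L_0$, and $|n_j|\to\infty$ because $y$ is not on the curves. We may assume that the $\ell_j$ converge. Since $H(y)$ is not special, their limit is transverse to a circle of the level $H(y)$, and $\rho'\ne0$ on this circle. By \eqref{aa},
\begin{equation}\label{shear}
Df^n=\begin{pmatrix}1&n\rho'(I)\\0&1\end{pmatrix},
\end{equation}
and the claim follows. Consequently every $g\in G$ maps $\ker dH$ to $\ker dH$ at all points of $U\setminus(N\cup g^{-1}N)$. So $dH\wedge d(H\circ g)$ vanishes on $U$, and by analyticity on $S$. This contradicts (T).

\emph{Suppose now that all curves are $\nu$-null.} Then the zero set of every nonzero analytic function is $\nu$-null. If $\nu$ is not invariant, take $L$ from Theorem \ref{curves}(b). Its closure has positive measure, so $H$ is not constant on $L$. Hence $L$ contains a graph $\theta=\varphi(I)$ over an interval $J$ on which $\rho'\neq0$. For large $n$ there is $I\in J$ with $n\rho(I)\in\mathbb Z$. At the corresponding point $L$ and $f^nL$ have slopes $\varphi'(I)$ and $\varphi'(I)+n\rho'(I)$. So they cross, a contradiction.

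Therefore $\nu$ is invariant, and we finish as is done for parabolic automorphisms in \cite{CD2}. The critical levels and the circles with rational $\rho$ form a $\nu$-null set. On the other circles the conditional measures of $\nu$ are uniform. So $\nu$ is preserved by the Hamiltonian flow of $H$, and hence by the Hamiltonian flows of all $H\circ g$, $g\in G$. The set where two of these vector fields are independent is open and invariant, and it has full measure by (T). As in Lemma \ref{trans}, on this set $\nu$ has a locally constant density with respect to $m$. The density is an invariant function, so by ergodicity it takes only one positive value.
\end{proof}

The \emph{standard map} with parameter $a\in\mathbb R$ is
$$
T_a(x,y)=(x+y+a\sin x,\ y+a\sin x),\qquad (x,y)\in(\mathbb R/2\pi\mathbb Z)^2 .
$$

\begin{thm}\label{standard}
Suppose that $\Gamma$ contains two different standard maps $T_a$ and $T_b$. Then, for any $p$, every ergodic stationary measure is the Lebesgue measure or the uniform measure on a finite orbit.
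\end{thm}

\begin{proof}
The map
$$
f=T_a^{-1}\circ T_b:\ (x,y)\mapsto(x,\ y+(b-a)\sin x)
$$
is a twist with $H=\cos x$. Put $x^+=x+y+a\sin x$. Then $(x,x^+)$ are coordinates on the torus and $H\circ T_a=\cos x^+$, so (T) holds. On an exceptional set both $x$ and $x^+$ take finitely many values, so the set is finite. The indicator of an invariant set is almost everywhere a function of $x$, because it is preserved by $f$. Since it is preserved by $T_a$, it is also almost everywhere a function of $x^+$. So it is almost everywhere constant. Now apply Theorem \ref{twist} and Lemma \ref{max}.
\end{proof}

\section{Expansion on average}

The following criterion is known (compare \cite{Chung, Pot, CD3}). Its first assumption is what the preceding sections provide.

\begin{lem}\label{crit}
Suppose that every stationary measure on $S$ is invariant, and that $PTS$ carries no invariant probability measure. Then the system is expanding on average.
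\end{lem}

\begin{proof}
Otherwise, for each $n$ there is a unit vector $v_n$ with $\int\log\|Dg^n_\omega v_n\|\,d\PP\le0$. Average the laws of the first $n$ positions of the line of $v_n$, and pass to a limit. We get a stationary measure $\eta$ on $PTS$ with
$$
\int\sum_ip_i\log\|Dg_i|_\ell\|\,d\eta(\ell)\le0 .
$$
We may take $\eta$ ergodic. Let $\nu$ be its projection to $S$. If $\lambda(\nu)=0$, all three exponents of $\eta$ vanish, and $\eta$ is invariant by Theorem \ref{IP}. If $\lambda(\nu)>0$, then by Birkhoff's theorem $\eta$-almost every line equals $E^s(\omega,x)$ for almost all $\omega$. So $\eta$ is the lift of $\nu$ to the graph of a line field $E$ with $Dg_iE(x)=E(g_ix)$ almost everywhere. Since $\nu$ is invariant, so is $\eta$. Both cases contradict the assumption.
\end{proof}

\begin{thm}\label{dichotomy}
For an admissible system on $\Sp$, either an analytic area-preserving diffeomorphism conjugates $G$ to a dense subgroup of $\mathrm{SO}(3)$, or the system is expanding on average for every $p$.
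\end{thm}

\begin{proof}
Suppose that expansion on average fails for some $p$. By Theorem \ref{sphere} and Lemma \ref{crit}, there is an invariant probability measure $\eta$ on $PT\Sp$. It is preserved by $\hat G$.

Let $o$ be a pole. Over $o$ the lift of $Y$ to $PT\Sp$ is nonzero and tangent to the fibre. Two of the fields $g_*Y$ are independent at $o$. Hence the lifts of the fields $h_*Y$, $h\in\hat G$, span the tangent space of $PT\Sp$ at the points over $o$, and by transitivity everywhere. Their flows preserve $\eta$. So in local coordinates the distributional density $\varphi$ of $\eta$ satisfies $d\varphi=\varphi\,\alpha$ for a smooth $1$-form $\alpha$. It follows that $\varphi$ is smooth, and by transitivity it is positive.

The conditional measures $\eta_x$ on the fibres are therefore defined at all points, and $(Dh)_*\eta_x=\eta_{hx}$ for all $x\in\Sp$ and $h\in\hat G$. The measure $\eta_o$ is preserved by $K$, so it is uniform. If $h\in\hat G$ fixes $o$, then $D_oh$ has determinant one and preserves the uniform measure on lines, so it is a rotation.

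Hence the images under $\hat G$ of the inner product at $o$ define a $\hat G$-invariant Riemannian metric with area form $m$. This metric is analytic, because near any point it is obtained from its value at that point by composing two analytic flows. It is homogeneous, so it has constant curvature. Thus it is isometric to the round metric of the same area, by an analytic orientation preserving map. This map conjugates $G$ to a subgroup of $\mathrm{SO}(3)$. The subgroup has dense orbits in $\Sp$, so it is dense.
\end{proof}

\begin{thm}\label{twistexp}
The system is expanding on average for every $p$ in each of the following cases:
\begin{enumerate}
\item condition {\rm (T)} holds and there is no exceptional set;
\item $\Gamma$ contains standard maps $T_a$ and $T_b$ with $b-a\notin\pi\mathbb Z$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorems \ref{twist} and \ref{standard} all stationary measures are invariant. In view of Lemma \ref{crit}, suppose that $\eta$ is an invariant probability measure on $PTS$. By the same theorems, either its projection is absolutely continuous, or we are in case (2) and the projection gives positive mass to a finite orbit.

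Let the projection be absolutely continuous. By \eqref{shear}, a line transverse to a circle with $\rho'\neq0$ is not recurrent under $f$. So, by Poincar\'e recurrence, $\eta$ is carried by the line field $\ker dH$. By invariance it is also carried by $\ker d(H\circ g)$ for every $g\in G$. By (T), for some $g$ these two fields differ almost everywhere, a contradiction.

In the remaining case, restrict $\eta$ to the fibres over a finite orbit $O$. The image and the preimage of $(x,y)$ under $T_a$ have first coordinates
$$
x^+=x+y+a\sin x,\qquad x^-=x-y .
$$
At a point of $O$ with $\cos x\ne0$, a power of $f$ fixes the point and has a nontrivial unipotent derivative. So the conditional measure of $\eta$ there is the Dirac mass at the line $dx=0$. Since $DT_a$ does not map this line to a line of the same kind, $O$ contains a point with $\cos x=0$.

Along the $f$-orbit of this point we have $Df=\mathrm{id}$, so the conditional measure is the same at all points of this orbit. Since $b-a\notin\pi\mathbb Z$, the coordinate $y$ takes at least three values on it, and so do $x^+$ and $x^-$. Hence $\cos x^+\ne0$ at one of its points. Pulling back by $T_a$, we see that the conditional measure is the Dirac mass at the line $dx^+=dx+dy=0$. In the same way $\cos x^-\ne0$ at one of its points, and the conditional measure is the Dirac mass at the line $dx-dy=0$. This is a contradiction.
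\end{proof}

\begin{rem}
Some condition on the parameters is needed in (2). The maps $T_0$ and $T_{2\pi}$ both fix the point $(\pi/2,0)$ and the tangent vector $(1,0)$ at it.
\end{rem}

\section{Stability}

We now combine our results with Theorem \ref{known}.

\begin{thm}\label{stable}
Let $(\Gamma,p)$ be an admissible system on $\Sp$, or a system which satisfies {\rm (T)} and has no exceptional set. Then it is asymptotically stable, with stationary measure $m$, and it has the e--property. For every $x\in S$ and $\varphi\in C(S)$,
$$
\frac1n\sum_{j=0}^{n-1}\varphi(g^j_\omega x)\to\int\varphi\,dm\qquad\text{for $\PP$-almost every }\omega .
$$
\end{thm}

\begin{proof}
There are no finite orbits. The measure $m$ is the only stationary measure, by Theorem \ref{sphere} in the first case and by Theorems \ref{twistexp} and \ref{known}(1) in the second. In particular all orbits of the semigroup are dense. The Strong Law of Large Numbers from every point holds for any Feller chain on a compact metric space with a unique stationary measure, by Breiman's theorem \cite{Br}.

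If the system is expanding on average, then $P^n\delta_x\to m$ for all $x$ by Theorem \ref{known}(2). Otherwise, by Theorems \ref{dichotomy} and \ref{twistexp}, it is conjugate to a system generating a dense subgroup of $\mathrm{SO}(3)$. This group is simple, so the generators do not lie in a coset of a proper closed normal subgroup. By the Kawada--It\^o theorem \cite{KI} the convolution powers converge to the Haar measure, and again $P^n\delta_x\to m$. Asymptotic stability follows by dominated convergence.

Let $\int\varphi\,dm=0$ and $\varepsilon>0$. By Baire's theorem there are $N$ and a nonempty open set $U$ such that $|P^{*n}\varphi|\le\varepsilon$ on $U$ for all $n\ge N$. By density of orbits and compactness, there is $N'$ such that from any point the chain visits $U$ by time $N'$ with probability at least $1-\varepsilon$. The strong Markov property gives $\|P^{*n}\varphi\|_\infty\le\varepsilon(1+\|\varphi\|_\infty)$ for $n\ge N+N'$. Thus $P^{*n}\varphi$ converges uniformly, and the e--property follows.
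\end{proof}

\begin{rem}
In all the expanding cases of Theorems \ref{dichotomy} and \ref{twistexp}, Theorem \ref{known}(3) gives exponential decay of correlations for rational probabilities. For example, let a fair coin choose between $T_a$ and $T_b$, where $b-a\notin\pi\mathbb Z$. Then almost every composition mixes exponentially fast, and every infinite orbit equidistributes. This holds however small $a$ and $b$ are, although for small parameters each map separately has many invariant circles. Expansion on average is a $C^1$-open condition, so these conclusions persist for all $C^1$-close area-preserving pairs of class $C^2$.
\end{rem}

\begin{rem}
Analyticity is used in an essential way in Section 4, to pass from stable directions to whole curves. Preservation of area excludes stationary measures with one zero and one negative exponent, which Theorems \ref{IP} and \ref{BR} do not cover. We do not know whether uniqueness in Theorem \ref{sphere} holds for minimal systems which are only $C^\infty$, or which do not preserve area.
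\end{rem}

\begin{thebibliography}{99}

\bibitem{Ant} V. A. Antonov, \emph{Modeling of processes of cyclic evolution type. Synchronization by a random signal}, Vestnik Leningrad. Univ. Mat. Mekh. Astronom. (1984), no. 2, 67--76.

\bibitem{AV} A. Avila, M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010), 115--178.

\bibitem{BLS} E. Bedford, M. Lyubich, J. Smillie, \emph{Polynomial diffeomorphisms of $\mathbb C^2$. IV}, Invent. Math. 112 (1993), 77--125.

\bibitem{BZ} T. B\'enard, Z. Zhang, \emph{Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.

\bibitem{BQ} Y. Benoist, J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011), 1111--1162.

\bibitem{BXY} A. Blumenthal, J. Xue, L.-S. Young, \emph{Lyapunov exponents for random perturbations of some area-preserving maps including the standard map}, Ann. of Math. 185 (2017), 285--310.

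\bibitem{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. 24 (2011), 231--280.

\bibitem{Br} L. Breiman, \emph{The strong law of large numbers for a class of Markov chains}, Ann. Math. Statist. 31 (1960), 801--803.

\bibitem{BRH} A. Brown, F. Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. 30 (2017), 1055--1132.

\bibitem{CD1} S. Cantat, R. Dujardin, \emph{Random dynamics on real and complex projective surfaces}, J. Reine Angew. Math. 802 (2023), 1--76.

\bibitem{CD2} S. Cantat, R. Dujardin, \emph{Invariant measures for large automorphism groups of projective surfaces}, arXiv:2110.04213.

\bibitem{CD3} S. Cantat, R. Dujardin, \emph{Hyperbolicity for large automorphism groups of projective surfaces}, arXiv:2211.02385.

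\bibitem{Chung} P. N. Chung, \emph{Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces}, arXiv:2006.03166.

\bibitem{Cr} H. Crauel, \emph{Extremal exponents of random dynamical systems do not vanish}, J. Dynam. Differential Equations 2 (1990), 245--291.

\bibitem{DKN} B. Deroin, V. Kleptsyn, A. Navas, \emph{Sur la dynamique unidimensionnelle en r\'egularit\'e interm\'ediaire}, Acta Math. 199 (2007), 199--262.

\bibitem{DD} J. DeWitt, D. Dolgopyat, \emph{Expanding on average diffeomorphisms of surfaces: exponential mixing}, arXiv:2410.08445.

\bibitem{DK} D. Dolgopyat, R. Krikorian, \emph{On simultaneous linearization of diffeomorphisms of the sphere}, Duke Math. J. 136 (2007), 475--505.

\bibitem{KI} Y. Kawada, K. It\^o, \emph{On the probability distribution on a compact group. I}, Proc. Phys.-Math. Soc. Japan 22 (1940), 977--998.

\bibitem{LQ} P.-D. Liu, M. Qian, \emph{Smooth ergodic theory of random dynamical systems}, Lecture Notes in Math. 1606, Springer, 1995.

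\bibitem{Mal} D. Malicet, \emph{Random walks on $\mathrm{Homeo}(S^1)$}, Comm. Math. Phys. 356 (2017), 1083--1116.

\bibitem{Mane} R. Ma\~n\'e, \emph{A proof of Pesin's formula}, Ergodic Theory Dynam. Systems 1 (1981), 95--102.

\bibitem{Pot} R. Potrie, \emph{A remark on uniform expansion}, arXiv:2103.02364.

\bibitem{SZ} T. Szarek, A. Zdunik, \emph{Stability of iterated function systems on the circle}, arXiv:1702.05356.

\bibitem{SZ2} T. Szarek, A. Zdunik, \emph{The Central Limit Theorem for function systems on the circle}, arXiv:1703.10465.

\end{thebibliography}

\end{document}
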